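\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Equation of state and mass spectrum for $d\geq5$]{The equation of state and the mass spectrum of the near-critical Ising model above four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M$ denote the magnetization of the nearest-neighbor Ising model on $\Z^d$, $d\geq5$. We prove that Landau's equation of state $h=bM^3-a(\beta-\beta_c)M$ is asymptotically exact at the critical point, on both sides of $\beta_c$ and down to $h=0$. We then consider the Gaussian process obtained by summing spins over hyperplanes, whose covariance is the Laplace transform of a mass spectral measure. Estimates on three moments show that, off the coexistence line, this measure collapses to a single atom in the near-critical limit. The process thus becomes an Ornstein--Uhlenbeck process, with squared mass proportional to $3bM^2-a(\beta-\beta_c)$.
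\end{abstract}
\maketitle

\section{Synopsis}
Landau's theory makes two predictions about a ferromagnet near its critical point. The first is that the field $h$ is a cubic polynomial in the magnetization $M$. The second is that the fluctuations around $M$ describe one free particle, whose squared mass is proportional to $\partial h/\partial M$. For the Ising model on $\Z^d$ with $d>4$, both are expected to be asymptotically exact, with renormalized coefficients. It has been known since \cite{AF86,ABF87} that $M$ has the predicted order of magnitude. To our knowledge the equation of state itself has remained open in every such dimension, and so has the mere convergence of $M(\beta,0)/\sqrt{\beta-\beta_c}$ or of $M(\beta_c,h)/h^{1/3}$. In this paper we prove the first prediction for all $d\geq5$, and the second at zero transverse momentum and off the coexistence line.

Our treatment of the fluctuations comes from Camia, Jiang and Newman \cite{CJN20}. They integrate the planar near-critical field along the spatial direction and obtain a Gaussian process whose covariance is the Laplace transform of a mass spectral measure. They then use scaling and the GHS inequality to compare with the critical model at short distances, and turn this comparison into information on the moments of that measure. In the plane the first moment is infinite. We carry out the same program for $d\geq5$. Here the comparison with zero field identifies the first moment and bounds the third, while the equation of state bounds the moment of order $-1$. The three estimates force equality in the Cauchy--Schwarz inequality, so only one mass survives.

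\section{Introduction}
\subsection{Background}
Throughout, $d\geq5$. We consider spins $\sigma_x=\pm1$, $x\in\Z^d$, with formal weight $\exp(\beta\sum\sigma_x\sigma_y+h\sum\sigma_x)$, the first sum being over nearest-neighbor edges. For $h>0$, $\av{\cdot}_{\beta,h}$ is the unique Gibbs state, and $\av{\cdot}_{\beta,0}$ is its limit as $h\downarrow0$. We write $t=\beta-\beta_c$ and
\begin{gather*}
M(\beta,h)=\av{\sigma_0}_{\beta,h},\qquad e(\beta,h)=\frac12\sum_{y\sim0}\av{\sigma_0\sigma_y}_{\beta,h},\\
G_{\beta,h}(x)=\av{\sigma_0;\sigma_x}_{\beta,h},\qquad \chi(\beta,h)=\sum_xG_{\beta,h}(x),
\end{gather*}
where the semicolon denotes covariance. A subscript $c$ refers to the point $(\beta_c,0)$. The closest earlier results are the following.
\begin{enumerate}
\item[(i)] For $t<0$, $\chi(\beta,0)$ is of order $1/|t|$ \cite{Aiz82}. Panis \cite{Pan24} proved that $|t|\chi(\beta,0)$ converges as $t\uparrow0$.
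\item[(ii)] For $t>0$, $M(\beta,0)$ is of order $t^{1/2}$, and $M(\beta_c,h)$ is of order $h^{1/3}$ \cite{AF86,ABF87}.
\item[(iii)] $G_c(x)$ is of order $|x|^{2-d}$ \cite{FSS76,DP25}. For large $d$ the lace expansion gives its asymptotics \cite{Sak07}. For $\beta\leq\beta_c$ and $h\geq0$, Panis \cite{Pan26} recently bounded $G_{\beta,h}$ and determined the exponents of the mass, leaving the scaling form open.
\item[(iv)] The Curie--Weiss magnetization is recovered in the limit $d\to\infty$ \cite{BKLS89}.
\end{enumerate}

Suppose that $h>0$ or $\beta<\beta_c$, so that $\chi<\infty$. The lattice version of the process of \cite{CJN20} is the centered stationary Gaussian sequence $X(n)$, $n\in\Z$, with covariance
\begin{equation}\label{eq:K}
K(n)=\sum_{y\in\Z^{d-1}}G_{\beta,h}(n,y).
\end{equation}
As in Theorem~1 of \cite{CJN20}, Newman's central limit theorem \cite{New80} shows that $X(n)$ is the limit of the centered and normalized magnetization of a large box in the hyperplane $\{x_1=n\}$. We need only the convergence of the covariances. With reflection positivity in hyperplanes through sites and between sites \cite{FILS78}, it shows that $(K(i+j))_{i,j\geq0}$ and $(K(i+j+1))_{i,j\geq0}$ are positive semidefinite. Since $K$ is summable, there is a unique finite measure $\rho$ on $(0,\infty]$, the \emph{mass spectral measure}, with
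\begin{equation}\label{eq:rho}
K(n)=\int e^{-m|n|}\,d\rho(m).
\end{equation}

\subsection{Main results}
Our first result is the equation of state.

\begin{theorem}\label{thm:eos}
There are constants $a,b,c_0\in(0,\infty)$, depending only on $d$, such that as $(\beta,h)\to(\beta_c,0)$ with $h\geq0$, the magnetization $M=M(\beta,h)$ satisfies
\begin{equation}\label{eq:eos}
h=bM^3-atM+o\left(M^3+|t|M\right).
\end{equation}
Moreover,
\begin{equation}\label{eq:energy}
e(\beta,h)=e_c+c_0t+\frac a2M^2+o\left(|t|+M^2\right).
\end{equation}
\end{theorem}

To describe the near-critical limit we set
\begin{equation}\label{eq:scale}
\beta=\beta_c+s^2\tau,\qquad h=s^3\eta,\qquad s\downarrow0,
\end{equation}
and let $\mu=\mu(\tau,\eta)$ be the largest real root of $b\mu^3-a\tau\mu=\eta$.

\begin{corollary}\label{cor:amp}
As $t\downarrow0$, $h\downarrow0$ and $t\uparrow0$ respectively,
\begin{equation}\label{eq:amp}
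M(\beta,0)\sim\sqrt{at/b},\qquad M(\beta_c,h)\sim(h/b)^{1/3},\qquad \chi(\beta,0)\sim\frac1{a|t|}.
\end{equation}
The energy $e(\cdot,0)$ has left derivative $c_0$ and right derivative $c_0+a^2/(2b)$ at $\beta_c$. Under \eqref{eq:scale}, locally uniformly in $\tau\in\R$ and $\eta>0$,
\begin{equation}\label{eq:widom}
M/s\to\mu,\qquad s^2\chi\to(3b\mu^2-a\tau)^{-1}.
\end{equation}
\end{corollary}
\begin{proof}
Divide \eqref{eq:eos} by $M$ and take $h=0$, or $t=0$, or let $h\downarrow0$ at fixed $t<0$. This gives \eqref{eq:amp}, and \eqref{eq:energy} then gives the two derivatives. For $\eta>0$ the cubic has only one nonnegative root, so $M/s\to\mu$. By the GHS inequality $\chi$ lies between the right and left difference quotients of $M$ in $h$ (see \eqref{eq:resp}), whence $s^2\chi\to\partial\mu/\partial\eta$.
\end{proof}

\begin{remark}
The third relation in \eqref{eq:amp} is the result of \cite{Pan24}. What is new about it is that the same constant $a$ governs the low-temperature side. The corner of $e(\cdot,0)$ is the jump of the specific heat predicted by Landau.
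\end{remark}

Our second result concerns the mass spectrum. Let $\rho_s(B)=s\rho(sB)$, so that $sK(n)=\int e^{-ms|n|}d\rho_s(m)$.

\begin{theorem}\label{thm:mass}
There is a constant $Z\in(0,\infty)$, depending only on $d$, with the following property. Suppose that $\eta>0$, or that $\eta=0$ and $\tau<0$, and let
\begin{equation}
m_*=\sqrt{Z(3b\mu^2-a\tau)}.
\end{equation}
Then under \eqref{eq:scale}, $\rho_s$ converges weakly to $\frac{Z}{2m_*}\delta_{m_*}$. Consequently, the finite-dimensional distributions of $\sqrt s\,X(\lfloor\xi/s\rfloor)$, $\xi\in\R$, converge to those of the stationary Ornstein--Uhlenbeck process with covariance $\frac{Z}{2m_*}e^{-m_*|\xi-\xi'|}$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:eos} includes the coexistence line $h=0$, $\beta>\beta_c$, but Theorem~\ref{thm:mass} and the limit of $\chi$ in \eqref{eq:widom} do not. Weak convergence of $\rho_s$ does not determine the bottom of its support. We obtain no rates of convergence.
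\end{remark}

\begin{remark}
Lemma~\ref{lem:ratio} adapts a second moment argument that Aizenman and Duminil-Copin \cite{AD21} used to prove mixing of random currents, and that Panis \cite{Pan24} used for the susceptibility. The exploration in Appendix~\ref{sec:iso} is a form of the backbone expansion of \cite{Aiz82,AF86}. Integration along curves of constant magnetization goes back to the extrapolation principles of \cite{AF86,ABF87}, where it gives inequalities.
\end{remark}

\section{Proof of the main results}
We begin with notation and some known facts. Let $|x|$ be the sup norm, $\Lambda_r=\{x:|x|\leq r\}$, $\cE$ the edge set of $\Z^d$, and $\cE_r$ the set of edges inside $\Lambda_r$. Put $\sigma_A=\prod_{x\in A}\sigma_x$ and $g(x)=(1+|x|)^{2-d}$, and $g(f)=g(u)+g(v)$ for an edge $f=\{u,v\}$. Note that $\sum g^2<\infty$. For $E\subset\cE$ and a field $\bh=(h_x)\geq0$, let $\av{\cdot}_{E,\beta,\bh}$ be the limit as $L\to\infty$ of the model with couplings on $E\cap\cE_L$ only. We omit $E$ when $E=\cE$. For constant fields this agrees with the earlier notation if $h>0$ or $\beta\leq\beta_c$. We use the Griffiths and FKG inequalities freely; see \cite{FV17}.

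The GHS inequality \cite{GHS70} says that $\av{\sigma_x;\sigma_y}$ is nonincreasing in $\bh\geq0$, or equivalently that
\begin{equation}\label{eq:GHS}
\av{\sigma_x;\sigma_u\sigma_v}\leq\av{\sigma_x;\sigma_u}\av{\sigma_v}+\av{\sigma_x;\sigma_v}\av{\sigma_u}.
\end{equation}
If $0<h_-\leq\bh\leq\bh'\leq h_+$ with $h_\pm$ constant, raising the field one site at a time gives
\begin{equation}\label{eq:resp}
G_{\beta,h_+}*(\bh'-\bh)(x)\leq\av{\sigma_x}_{\beta,\bh'}-\av{\sigma_x}_{\beta,\bh}\leq G_{\beta,h_-}*(\bh'-\bh)(x).
\end{equation}
For $\beta<\beta_c$ one may take $h_-=0$.

Since $M(\beta_c,0)=0$ \cite{AF86,ADS15}, $\av{\cdot}_{\beta,\bh}$ converges to $\av{\cdot}_c$ when $\beta\to\beta_c$ and $\sup\bh\to0$. Also, for finite $B$, uniformly in $E$, $\beta\leq\beta_c$ and $h\geq0$,
\begin{equation}\label{eq:local}
0\leq\av{\sigma_B}_{E,\beta,h}-\av{\sigma_B}_{E\cap\cE_R,\beta,h}\to0\quad\text{as }R\to\infty.
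\end{equation}
Indeed, the difference is at most the effect on $\av{\sigma_B}$ of plus boundary conditions outside $\Lambda_R$. By FKG this is at most their effect on $\sum_{x\in B}\av{\sigma_x}$, which by the GHS and Griffiths inequalities is largest for $h=0$, $E=\cE$ and $\beta=\beta_c$.

For $\beta$ near $\beta_c$ and $h\geq0$ we have
\begin{equation}\label{eq:IR}
G_{\beta,h}(x)\leq Cg(x),\qquad G_c(x)\geq cg(x).
\end{equation}
The first bound is the infrared bound \cite{FSS76} in its pointwise form \cite{Sok82}, and the second is Theorem~1.4 of \cite{DP25}. The Fourier transform of $K$ is
\begin{equation}\label{eq:Khat}
\hat K(k)=\int\frac{\sinh m}{\cosh m-\cos k}\,d\rho(m)\leq\frac1{2\beta(1-\cos k)},
\end{equation}
again by \cite{FSS76}. Thus on $(0,\pi]$ the function $\hat K(k)$ is nonincreasing and $(1-\cos k)\hat K(k)$ is nondecreasing.

A sequence $(\beta_n,\bh_n)$ will be called \emph{admissible} if $\beta_n\to\beta_c$, $0<\inf\bh_n\leq\sup\bh_n\to0$ and, writing $\av{\cdot}_n$ for its states and $M_n=\av{\sigma_0}_n$,
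\begin{equation}\label{eq:adm}
\frac{\av{\sigma_u}_n}{M_n}\to1\ \text{ for each }u,\qquad \sup_{n,u}\frac{\av{\sigma_u}_n}{M_n}<\infty,\qquad\frac{\sup\bh_n}{M_n}\to0.
\end{equation}
For constant fields \eqref{eq:adm} is automatic. Indeed $M/h$ is nonincreasing in $h$, so $\liminf M_n/h_n\geq M(\beta_c,h)/h\geq ch^{-2/3}$ for every small $h$.

The three ingredients below are proved in Appendices~\ref{sec:energy}, \ref{sec:iso} and \ref{sec:UV}.

\begin{proposition}\label{prop:energy}
There are constants $a\geq0$ and $c_0>0$ such that for every admissible sequence and every $y\sim0$, with $t_n=\beta_n-\beta_c$,
\begin{equation}\label{eq:E1}
d\,\av{\sigma_0\sigma_y}_n=e_c+c_0t_n+\frac a2M_n^2+o(|t_n|+M_n^2).
\end{equation}
If $\beta_n\leq\beta_c$, then moreover
\begin{equation}\label{eq:E2}
d\,\av{\sigma_0\sigma_y}_n=e(\beta_n,0)+\frac a2M_n^2+o(M_n^2).
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:iso}
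As $h\downarrow0$, $h/M(\beta_c,h)^3$ converges to some $b\in(0,\infty)$.
\end{proposition}

\begin{proposition}\label{prop:UV}
There is $Z\in(0,\infty)$ such that, at $h=0$ and $t<0$, $k^2\hat K(k)\to Z$ when $k\downarrow0$ and $t/k^2\to0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:eos}]
Since \eqref{eq:E1} and \eqref{eq:E2} hold along all sequences of constant positive fields, their errors are uniform, and we may let $h\downarrow0$. This proves \eqref{eq:energy}.

Let $P(\beta,h)$ be the pressure, and for $0\leq v<1$ let
\begin{equation}
\Gamma(\beta,v)=\max_{h\geq0}\,[hv-P(\beta,h)].
\end{equation}
The maximum is attained at a field $h(\beta,v)\leq\operatorname{artanh}v$, at which the magnetization is $\max(v,M(\beta,0))$. The function $\Gamma(\beta,\cdot)$ is convex, and $h$ is a subgradient of it at $M(\beta,h)$. Since $P$ is jointly convex, $-\Gamma(\cdot,v)$ is convex. It lies below $P(\cdot,h(\beta,v))-h(\beta,v)v$ and touches it at $\beta$. Now $\partial_\beta P=e$ for $h>0$, and for all but countably many $\beta$ when $h=0$. Hence
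\begin{equation}\label{eq:dGamma}
-\partial_\beta\Gamma(\beta,v)=e(\beta,h(\beta,v))\quad\text{for almost every }\beta.
\end{equation}
By Proposition~\ref{prop:iso}, $\Gamma(\beta_c,v)-\Gamma(\beta_c,0)=\frac b4v^4+o(v^4)$.

Fix $\epsilon\in(0,1/2)$. We may assume $M=M(\beta,h)>0$. Set
\[
v_\pm=(1\pm\epsilon)M,\qquad\mathcal L(v)=\frac b4v^4-\frac a2tv^2,\qquad\mathcal R=M^4+|t|M^2.
\]
We claim that as $(\beta,h)\to(\beta_c,0)$,
\begin{align}
\Gamma(\beta,v_+)-\Gamma(\beta,M)&=\mathcal L(v_+)-\mathcal L(M)+o(\mathcal R),\label{eq:up}\\
\Gamma(\beta,M)-\Gamma(\beta,v_-)&\geq\mathcal L(M)-\mathcal L(v_-)+o(\mathcal R).\label{eq:down}
\end{align}
To see this, integrate \eqref{eq:dGamma} from $\beta_c$ to $\beta$. If $t\leq0$, both relations hold with equality by \eqref{eq:E2}. Let $t>0$ and $\beta'\in[\beta_c,\beta]$. Since $M(\beta',0)\leq M$, the magnetization at $(\beta',h(\beta',v))$ equals $v$ for $v=M$ and $v=v_+$, and lies in $[v_-,M]$ for $v=v_-$. Insert \eqref{eq:energy}. The terms $e_c+c_0(\beta'-\beta_c)$ cancel in the differences. The error is $o(t^2+tM^2)$, which is $o(\mathcal R)$ because $t\leq CM^2$ \cite{ABF87}. As $a\geq0$, the claim follows.

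By convexity, $\epsilon Mh$ is at least the left side of \eqref{eq:down} and at most the left side of \eqref{eq:up}. Therefore
\[
Mh=M\mathcal L'(M)+O(\epsilon\mathcal R)+o(\mathcal R)/\epsilon,
\]
and \eqref{eq:eos} follows since $\epsilon$ is arbitrary. Finally, letting $h\downarrow0$ at fixed $t<0$ gives $1/\chi(\beta,0)=a|t|+o(|t|)$. Since $\chi(\beta,0)\leq C/|t|$ \cite{Aiz82}, we have $a>0$.
\end{proof}

For Theorem~\ref{thm:mass} we first show that, along a curve of constant magnetization, $1/\hat K$ changes at a rate that does not depend on the momentum. This lets us move to a temperature at which the field is a small perturbation.

\begin{proof}[Proof of Theorem \ref{thm:mass}]
Fix $p>0$. We parametrize by $(\tau,\mu)$, with $\eta=b\mu^3-a\tau\mu$, and write $Y_s(\tau,\mu)=s^2\hat K(sp)$. The allowed values are $\mu>0$ with $\eta>0$, and $\mu=0$ with $\tau<0$. By Corollary~\ref{cor:amp}, in both cases
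\[
s^2\chi\to\chi_*:=(3b\mu^2-a\tau)^{-1}.
\]

\emph{Step 1: changing the temperature.} We claim that for allowed $(\tau,\mu)$ and $T>0$,
\begin{equation}\label{eq:Ric}
Y_s(\tau-T,\mu)=\frac{Y_s(\tau,\mu)}{1+aTY_s(\tau,\mu)}+o(1).
\end{equation}
First let $\mu>0$. By the monotonicity properties after \eqref{eq:Khat}, we may replace $sp$ by $k=2\pi/N$ with $N=\lceil2\pi/(sp)\rceil$. Let $\tau'$ range over $[\tau-T,\tau]$, and let $\beta,h$ be the parameters corresponding to $(\tau',\mu)$. For small fixed $\epsilon>0$ consider the periodic field
\[
h_x=h+\epsilon s^3\cos(kx_1),
\]
and put $u(x)=\av{\sigma_x}_{\beta,\bh}/s$. All errors below are uniform in $\tau'$ and $x$. The $O$-terms do not depend on $s$, and $o(1)$ refers to $s\downarrow0$ at fixed $\epsilon$.

Let $h_\pm=h\pm\epsilon s^3$. By \eqref{eq:widom}, $s^2[\chi(\beta,h_-)-\chi(\beta,h_+)]=O(\epsilon)+o(1)$. Applying \eqref{eq:resp} to the pairs $(h_-,\bh)$ and $(h_-,h)$ and subtracting, we get
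\begin{equation}\label{eq:lin}
u(x)=\mu+\epsilon Y_s(\tau',\mu)\cos(kx_1)+O(\epsilon^2)+o(1).
\end{equation}
A unit translation changes $\bh$ by $O(s^4)$, and hence by \eqref{eq:resp} it changes $u$ by $O(s)$. So these fields, translated arbitrarily, form admissible sequences.

Let $Q(\tau')=s^{-4}[P(\beta,\bh)-P(\beta,h)]$, where $P$ is the pressure per site, and let a bar denote the average over a period. Increments of $P$ are integrals of the mean energy and magnetization, as one sees by passing to the limit from finite volume. Integrating in $\epsilon$ and using \eqref{eq:lin},
\[
Q(\tau')=\frac{\epsilon^2}4Y_s(\tau',\mu)+O(\epsilon^3)+o(1).
\]
On the other hand $d\beta/d\tau'=s^2$ and $dh/d\tau'=-a\mu s^3$, so \eqref{eq:E1} and \eqref{eq:lin} give
\begin{align*}
\frac{dQ}{d\tau'}&=\frac a2\left(\overline{u^2}-\mu^2\right)-a\mu(\bar u-\mu)+o(1)=\frac a2\,\overline{(u-\mu)^2}+o(1)\\
&=\frac{a\epsilon^2}4Y_s(\tau',\mu)^2+O(\epsilon^3)+o(1).
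\end{align*}
Compare the two displays, and let $s\downarrow0$ and then $\epsilon\downarrow0$. Uniformly in $\tau'$,
\[
Y_s(\tau,\mu)-Y_s(\tau',\mu)-a\int_{\tau'}^{\tau}Y_s(\tau'',\mu)^2\,d\tau''\to0.
\]
Since $0\leq Y_s\leq s^2\chi$ is bounded, Gronwall's lemma yields \eqref{eq:Ric}.

For $\tau<0$, the GHS inequality $G_{\beta,h}\leq G_{\beta,0}$ shows that the two Fourier transforms differ by at most $\chi(\beta,0)-\chi(\beta,h)$. Thus
\begin{equation}\label{eq:cmp}
\limsup_{s\downarrow0}|Y_s(\tau,0)-Y_s(\tau,\mu)|\leq\frac1{a|\tau|}-\frac1{a|\tau|+3b\mu^2}.
\end{equation}
Letting $\mu\downarrow0$ extends \eqref{eq:Ric} to $\mu=0$.

\emph{Step 2: zero field.} Apply \eqref{eq:Ric} with $\mu=0$ between a given $\tau<0$ and some $\tau_1\in(\tau,0)$. By Proposition~\ref{prop:UV}, $\limsup_s|Y_s(\tau_1,0)-Z/p^2|\to0$ as $\tau_1\uparrow0$. Therefore
\begin{equation}\label{eq:zero}
Y_s(\tau,0)\to(p^2/Z-a\tau)^{-1}.
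\end{equation}

\emph{Step 3: moments of the spectral measure.} Fix an allowed $(\tau,\mu)$. Taking $k=0$ and $k=\pi$ in \eqref{eq:Khat} gives
\[
\int\frac2m\,d\rho_s\leq s^2\chi,\qquad\rho_s([A,\infty])\leq\frac s{4\beta\tanh(sA/2)}.
\]
So the measures $\rho_s$ are bounded, and tight on $(0,\infty)$ as $s\downarrow0$. Let $\rho_*$ be a subsequential limit. Then
\begin{equation}\label{eq:m1}
\int\frac2m\,d\rho_*\leq\chi_*,
\end{equation}
and along the subsequence, for every $p>0$,
\[
Y_s(\tau,\mu)\to\mathcal Y(p):=\int\frac{2m}{m^2+p^2}\,d\rho_*(m).
\]
Here we used that $s\sinh(sm)/(\cosh sm-\cos sp)$ is bounded and converges locally uniformly in $m$. For large $T$, relations \eqref{eq:Ric}, \eqref{eq:cmp} and \eqref{eq:zero} give
\[
\left|\frac1{p^2/Z+a(T-\tau)}-\frac{\mathcal Y(p)}{1+aT\mathcal Y(p)}\right|\leq\frac1{a(T-\tau)}-\frac1{a(T-\tau)+3b\mu^2}.
\]
Multiply by $(aT)^2$ and let $T\to\infty$. We find that $\mathcal Y(p)>0$ and
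\begin{equation}\label{eq:large}
\left|\frac1{\mathcal Y(p)}-\frac{p^2}Z+a\tau\right|\leq3b\mu^2.
\end{equation}
In particular $1/\mathcal Y(p)\leq p^2/Z+1/\chi_*$. Now let $p\to\infty$. By monotone convergence and \eqref{eq:large},
\begin{align}
\int2m\,d\rho_*&=\lim p^2\mathcal Y(p)=Z,\label{eq:m2}\\
\int2m^3\,d\rho_*&=\lim p^2\left[Z-p^2\mathcal Y(p)\right]\leq Z^2/\chi_*.\label{eq:m3}
\end{align}
Combining \eqref{eq:m1}, \eqref{eq:m2} and \eqref{eq:m3} with the Cauchy--Schwarz inequality,
\[
Z^2=\left(\int2m\,d\rho_*\right)^2\leq\int2m^3\,d\rho_*\int\frac2m\,d\rho_*\leq Z^2.
\]
Hence $\rho_*$ is a single atom, and \eqref{eq:m1} is an equality. Together with \eqref{eq:m2}, this places the atom at $\sqrt{Z/\chi_*}=m_*$ with weight $Z/(2m_*)$. All subsequential limits therefore coincide. The statement about $X$ follows from \eqref{eq:rho}.
\end{proof}

\appendix
\renewcommand*{\thelemma}{\Alph{lemma}}
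\setcounter{lemma}{0}

\section{Odd correlations divided by the magnetization}\label{sec:ratio}
We use random currents \cite{GHS70,Aiz82} on a finite graph, with a ghost vertex $\gh$ joined to each $x$ by the coupling $h_x$. We put $\sigma_\gh=1$. A current $\bn$ has weight $w(\bn)=\prod_fJ_f^{\bn_f}/\bn_f!$, where $J_f$ is the coupling of the edge $f$, and its sources $\partial\bn$ are the sites other than $\gh$ of odd degree. Let $\bW^{A,B}$ be the measure on pairs $(\bn_1,\bn_2)$ with sources $A$ and $B$ and weight $w(\bn_1)w(\bn_2)$, normalized so that $\mathbf P=\bW^{\emptyset,\emptyset}$ is a probability measure. Its total mass is $\av{\sigma_A}\av{\sigma_B}$. Connections refer to $\bn_1+\bn_2$, and $\cC$ is the set of sites connected to $\gh$.

The switching lemma says that the mass of an event that depends on $\bn_1+\bn_2$ and implies $x\leftrightarrow y$ is unchanged when $A$ and $B$ are replaced by their symmetric differences with $\{x,y\}\setminus\{\gh\}$. In particular,
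\begin{equation}\label{eq:sw}
\bW^{A,\emptyset}[x\leftrightarrow y]=\av{\sigma_A\sigma_x\sigma_y}\av{\sigma_x\sigma_y}.
\end{equation}

\begin{lemma}\label{lem:ratio}
Let $(\beta_n,\bh_n)$ be admissible and $E\subset\cE$. Assume either that $\cE\setminus E$ is finite, or that $\beta_n=\beta_c$, the fields are constant and $\sum_{f\notin E}g(f)<\infty$. Then $\av\Phi_{E,\beta_n,\bh_n}/M_n$ converges for every odd local function $\Phi$.
\end{lemma}

\begin{proof}
Suppose first that $\cE\setminus E$ is finite. Fix $r$ so that $\Lambda_r$ contains the support of $\Phi$ and $F=\cE_r$ contains $\cE\setminus E$. A prime will denote expectation with the edges of $F$ deleted. Restoring edges of $F$ is a local even reweighting. So it suffices to prove that $\av{\sigma_A}_n'/M_n$ converges for every $A\subset\Lambda_r$ of odd cardinality. Constants may depend on $r$.

The Griffiths inequality $\av{\sigma_B\sigma_{B'}}\av{\sigma_{B'}}\leq\av{\sigma_B}$ gives, for odd $A$ and even $A'$ in $\Lambda_r$,
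\begin{equation}\label{eq:Gr}
\av{\sigma_A}_n\leq CM_n,\quad\av{\sigma_A\sigma_u}_c\leq CG_c(u),\quad\av{\sigma_{A'}\sigma_u\sigma_v}_c\leq CG_c(u-v).
\end{equation}
Pass to a subsequence along which $\av{\sigma_A}_n'/M_n\to\lambda_A$ for all odd $A\subset\Lambda_r$. Set
\[
V_R=\sum_{u\in\Lambda_R}G_c(u),\qquad X_A(R)=\frac1{V_R}\sum_{u\in\Lambda_R}\av{\sigma_A\sigma_u}_c'.
\]
By \eqref{eq:IR}, $V_R$ is of order $R^2$ and $V_{R+1}/V_R\to1$. The main step is to show that
\begin{equation}\label{eq:lower}
\lambda_A\geq X^*:=\limsup_{R\to\infty}X_A(R).
\end{equation}

Work on a large box with $F$ deleted. For sites $u,v$ let $T=A\cup\{u,\gh\}$. We first prove a variant of the three-point bound in the appendix of \cite{AD21}:
\begin{equation}\label{eq:three}
\bW^{A,\emptyset}[u,v\in\cC]\leq\av{\sigma_A\sigma_u}'\av{\sigma_u\sigma_v}'\av{\sigma_v}'+\av{\sigma_u}'\sum_{z\in T}\av{\sigma_A\sigma_u\sigma_z\sigma_v}'\av{\sigma_z\sigma_v}'.
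\end{equation}
By switching, the left side is at most $\bW^{A\triangle\{u\},\{u\}}[v\leftrightarrow T]$. Let $H$ be the cluster of $v$, and let a subscript $H^c$ denote the model with $H$ removed. Define
\[
\xi_1=1_{\{H\cap T=\emptyset\}}\frac{\av{\sigma_A\sigma_u}'_{H^c}}{\av{\sigma_A\sigma_u}'},\qquad\xi_2=1_{\{u,\gh\notin H\}}\frac{\av{\sigma_u}'_{H^c}}{\av{\sigma_u}'}.
\]
Both lie in $[0,1]$. Conditioning on $H$, and writing $\mathbf E$ for expectation under $\mathbf P$,
\begin{align*}
\bW^{A\triangle\{u\},\{u\}}[v\leftrightarrow T]&=\av{\sigma_A\sigma_u}'\av{\sigma_u}'\,\mathbf E[1-\xi_1\xi_2],\\
\bW^{A\triangle\{u\},\emptyset}[v\leftrightarrow T]&=\av{\sigma_A\sigma_u}'\,\mathbf E[1-\xi_1],\\
\bW^{\emptyset,\{u\}}[v\leftrightarrow\gh]&=\av{\sigma_u}'\,\mathbf E[1-\xi_2].
\end{align*}
Now $1-\xi_1\xi_2\leq(1-\xi_1)+(1-\xi_2)$, and \eqref{eq:three} follows from \eqref{eq:sw} and a union bound over $T$.

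Let the box increase to $\Z^d$, divide by $M_n$ and let $n\to\infty$. The term $z=\gh$ disappears, and by \eqref{eq:adm} and \eqref{eq:Gr},
\begin{equation}\label{eq:second}
\limsup M_n^{-1}\bW^{A,\emptyset}[u,v\in\cC]\leq\left[\av{\sigma_A\sigma_u}_c'+CG_c(v)\right]G_c(u-v).
\end{equation}
By \eqref{eq:GHS}, deleting $F$ lowers $\av{\sigma_u}_n$ by at most $CM_n\sum_{z\in\Lambda_r}\av{\sigma_u\sigma_z}_n$. So \eqref{eq:sw} gives
\begin{equation}\label{eq:first}
\liminf M_n^{-1}\bW^{A,\emptyset}[u\in\cC]\geq\av{\sigma_A\sigma_u}_c'-Cg(u)^2.
\end{equation}
Let $N_R=|\cC\cap\Lambda_R|/V_R$. In the same limit, integrals against $M_n^{-1}\bW^{A,\emptyset}$ satisfy the following bounds. That of $N_R$ is at least $X_A(R)-C/V_R$, by \eqref{eq:first}. That of $N_R^2$ is at most $CV_{2R}/V_R\leq C$, by \eqref{eq:second}. That of $N_RN_{R'}$ is at most
\[
X_A(R)\frac{V_{R+R'}}{V_{R'}}+\frac{C|\Lambda_R|}{V_RV_{R'}}\sum_xg(x)^2,
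\]
which tends to $X_A(R)$ as $R'\to\infty$. Given $\epsilon>0$ and $J\geq1$, choose large, rapidly increasing radii $R_1,\dots,R_J$ with $X_A(R_j)$ close to $X^*$. The measure $M_n^{-1}\bW^{A,\emptyset}$ has limiting total mass $\lambda_A$. The Cauchy--Schwarz inequality for $J^{-1}\sum_jN_{R_j}$ thus gives
\[
(X^*-\epsilon)_+^2\leq\lambda_A(X^*+\epsilon+C/J),
\]
which proves \eqref{eq:lower}.

To turn \eqref{eq:lower} into an equality, expand
\begin{equation}\label{eq:expand}
\sigma_0\exp\Big(\beta\sum_{f\in F}\sigma_f\Big)=\sum_{A\subset\Lambda_r\text{ odd}}c_A(\beta)\sigma_A.
\end{equation}
All $c_A(\beta)$ are strictly positive because $\Lambda_r$ is connected. Take the primed expectation of \eqref{eq:expand} along the sequence, and that of \eqref{eq:expand} times $\sigma_u$ at the critical point. For every $R$ this gives
\[
\sum_Ac_A(\beta_c)\lambda_A=\Big\langle\exp\Big(\beta_c\sum_{f\in F}\sigma_f\Big)\Big\rangle'_c=\sum_Ac_A(\beta_c)X_A(R).
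\]
With \eqref{eq:lower}, it follows that $\lambda_A=\lim_RX_A(R)$ for each $A$. This does not depend on the subsequence, which settles the first case.

In the second case, let $\Lambda_r$ contain the support of $\Phi$ and again put $F=\cE_r$. For $R>r$ let $E_1=E\cup F$ and $E_2=E_1\cup(\cE\setminus\cE_R)$. We omit $\beta_c$ and $h_n$ from the notation, and let $z_i=\av{\exp(\beta_c\sum_{f\in F}\sigma_f)}_{E_i\setminus F}$. By \eqref{eq:expand},
\[
\sum_Ac_A(\beta_c)\left[\av{\sigma_A}_{E_2\setminus F}-\av{\sigma_A}_{E\setminus F}\right]=z_2\av{\sigma_0}_{E_2}-z_1\av{\sigma_0}_{E_1}.
\]
Each bracket is nonnegative. The right side is at most $\epsilon(R)M_n$, where $\epsilon(R)\to0$ uniformly in $n$. Indeed $z_2-z_1\to0$ by \eqref{eq:local}, while \eqref{eq:GHS} and $\av{\sigma_0;\sigma_u}\leq G_c(u)$ give
\[
\av{\sigma_0}_{E_2}-\av{\sigma_0}_{E_1}\leq CM_n\sum_{f\notin E\cup\cE_R}g(f).
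\]
The first case applies to $E_2\setminus F$, so $\av{\sigma_A}_{E\setminus F}/M_n$ converges. Restoring the edges of $E\cap F$ completes the proof, since the normalization converges by \eqref{eq:local}.
\end{proof}

\section{The energy to second order in $M$}\label{sec:energy}
We need the following form of the Simon--Lieb inequality \cite{Sim80,Lie80}. At zero field, for couplings $J\geq J'\geq0$,
\begin{equation}\label{eq:SL}
\av{\sigma_x\sigma_y}_J-\av{\sigma_x\sigma_y}_{J'}\leq\sum_{(u,v)}\av{\sigma_x\sigma_u}_{J'}(J_{uv}-J'_{uv})\av{\sigma_v\sigma_y}_J,
\end{equation}
the sum being over oriented edges. To see it, realize $J-J'$ by extra parallel edges. Take $\bn_1$ on the larger graph with sources $\{x,y\}$, and $\bn_2$ on the smaller graph with no sources. By the switching lemma for nested graphs (Lemma~2.2 of \cite{ADS15}), the left side is the mass of the event that $x$ and $y$ are not connected in the smaller graph. On that event $x$ is connected in the smaller graph to an endpoint $u$ of an extra edge $uv$ on which $\bn_1$ is odd. Switching $\{x,u\}$ and then changing the parity of that edge, at a cost $\tanh(J_{uv}-J'_{uv})$, gives \eqref{eq:SL}.

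In the rest of this appendix, $E$ and $(\beta_n,\bh_n)$ are as in Lemma~\ref{lem:ratio}. Currents live on $\Lambda_{L_n}$, with edges in $E$ and parameters $(\beta_n,\bh_n)$. By a diagonal argument we take $L_n$ so large that each finite-volume spin correlation used below is within $o(M_n^2)$ of its infinite-volume limit.

\begin{lemma}\label{lem:cluster}
For every $r$ and every nonempty $U\subset\Lambda_r$, the sequence $M_n^{-2}\mathbf P[\cC\cap\Lambda_r=U]$ converges.
\end{lemma}
\begin{proof}
Fix $u\in U$. By switching, the probability equals $\bW^{\{u\},\{u\}}[\cC\cap\Lambda_r=U]$. This measure is the product of two copies of a measure on single currents, of total mass at most $CM_n$. Let $R>2r$. Under the single-current measure, the mass of the currents with a given restriction $\mathbf k$ to $E\cap\cE_R$ is
\[
w(\mathbf k)\Big\langle\sigma_u\sigma_{\partial\mathbf k}\exp\Big(-\beta_n\sum_{f\in E\cap\cE_R}\sigma_f\Big)\Big\rangle_{E,\beta_n,\bh_n}.
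\]
The observable is odd and local, and $w(\mathbf k)$ is summable. By Lemma~\ref{lem:ratio}, $M_n^{-2}\bW^{\{u\},\{u\}}[\mathcal A]$ therefore converges for every event $\mathcal A$ that depends only on $\cE_R$.

It remains to compare $\{v\in\cC\}$, for $v\in\Lambda_r$, with the event that $v$ is connected within $\cE_R$ to $\{z:|z|=R\}$. If only the first occurs, some ghost edge at a site of $\Lambda_R$ is used. This has mass at most $CM_n\sum_{z\in\Lambda_R}h_z=o(M_n^2)$. For the case where only the second occurs, condition on $\cC$. Outside $\cC$ the two currents are sourceless and at zero field, so by \eqref{eq:sw} the conditional probability is at most $\sum_{|z|=R}\av{\sigma_v\sigma_z}_n^2$. The limit of this sum is at most $CR^{3-d}$. Letting $R\to\infty$ proves the lemma.
\end{proof}

Let $E[\cC]$ be the set of edges of $E$ that do not touch $\cC$. For $x\neq y$, switching and conditioning on $\cC$ give the well-known identity
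\begin{equation}\label{eq:trunc}
\av{\sigma_x;\sigma_y}_{E,\beta_n,\bh_n}=\bW^{\{x,y\},\emptyset}[x\notin\cC]=\mathbf E\,\av{\sigma_x\sigma_y}_{E[\cC],\beta_n,0}.
\end{equation}

\begin{lemma}\label{lem:two}
Let $x\neq y$ and $\beta_n'=\min(\beta_n,\beta_c)$. Then
\[
\kappa_n=\frac{\av{\sigma_x}_{E,\beta_n,\bh_n}\av{\sigma_y}_{E,\beta_n,\bh_n}+\mathbf E\,\av{\sigma_x\sigma_y}_{E[\cC],\beta_n',0}-\av{\sigma_x\sigma_y}_{E,\beta_n',0}}{M_n^2}
\]
converges. In particular, if $\beta_n\leq\beta_c$, then
\[
M_n^{-2}\left[\av{\sigma_x\sigma_y}_{E,\beta_n,\bh_n}-\av{\sigma_x\sigma_y}_{E,\beta_n,0}\right]
\]
converges to the same limit.
\end{lemma}
\begin{proof}
The first term is covered by Lemma~\ref{lem:ratio}. Since $\mathbf P[u\in\cC]\leq CM_n^2$, \eqref{eq:SL} shows that replacing $\cC$ by $\cC\cap\Lambda_r$ changes $\kappa_n$ by at most $C\sum_{|u|\geq r}g(u)^2$. After this replacement, the last two terms equal
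\[
-\sum_{\emptyset\neq U\subset\Lambda_r}\frac{\mathbf P[\cC\cap\Lambda_r=U]}{M_n^2}\left[\av{\sigma_x\sigma_y}_{E,\beta_n',0}-\av{\sigma_x\sigma_y}_{E[U],\beta_n',0}\right].
\]
This converges by Lemma~\ref{lem:cluster} and \eqref{eq:local}. Let $r\to\infty$. The last assertion follows from \eqref{eq:trunc}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:energy}]
Take $E=\cE$, $x=0$ and $y\sim0$. Interlacing two admissible sequences gives an admissible sequence, so $\kappa=\lim\kappa_n$ does not depend on the sequence. Using constant fields and $\beta_n=\beta_c$, we see that $\kappa$ is nonnegative and does not depend on $y$. With $a=2d\kappa$, Lemma~\ref{lem:two} gives \eqref{eq:E2}.

Put $c_0=d\sum_{f\in\cE}\av{\sigma_0\sigma_y;\sigma_f}_c>0$. At zero field and $\beta\leq\beta_c$, the Lebowitz inequality \cite{Leb74} gives $0\leq\av{\sigma_0\sigma_y;\sigma_f}\leq Cg(f)^2$. So $c_0<\infty$, and $e(\beta,0)=e_c+c_0t+o(t)$ as $t\uparrow0$ by dominated convergence. This proves \eqref{eq:E1} for $\beta_n\leq\beta_c$.

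For $\beta_n>\beta_c$, by \eqref{eq:trunc} and Lemma~\ref{lem:two} it remains to show that
\begin{equation}\label{eq:c0}
\frac1{t_n}\mathbf E\left[\av{\sigma_0\sigma_y}_{E[\cC],\beta_n,0}-\av{\sigma_0\sigma_y}_{E[\cC],\beta_c,0}\right]\to\frac{c_0}d.
\end{equation}
Raise the couplings from $\beta_c$ to $\beta_n$ first outside $\cE_r$ and then inside. By \eqref{eq:SL} and \eqref{eq:trunc}, the first stage contributes a nonnegative amount that is at most
\[
\sum_{(u,v):\,uv\notin\cE_r}G_c(u)\av{\sigma_v;\sigma_y}_n.
\]
In finite volume $\sum_v\av{\sigma_v;\sigma_y}_n\leq1/\inf\bh_n$ by GHS, and $G_c$ vanishes at infinity. So the sum converges to its infinite-volume value as the box grows, and we may take $L_n$ large enough for this too. By GHS and \eqref{eq:IR}, that value is at most $Cr^{4-d}$.

The second stage contributes an average of $\sum_{f\in\cE_r}\av{\sigma_0\sigma_y;\sigma_f}$ over zero-field models on $E[\cC]$ with couplings in $[\beta_c,\beta_n]$. For each $R$, the event $\cC\cap\Lambda_R=\emptyset$ has probability tending to $1$. On this event, a correlation $\av{\sigma_B}$ in any of these models lies between $\av{\sigma_B}_{\cE_R,\beta_c,0}$ and $\av{\sigma_B}_n$. Hence the second stage converges to $\sum_{f\in\cE_r}\av{\sigma_0\sigma_y;\sigma_f}_c$. Letting $r\to\infty$ proves \eqref{eq:c0}.
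\end{proof}

\section{The critical isotherm}\label{sec:iso}
\begin{proof}[Proof of Proposition \ref{prop:iso}]
Let $\beta<\beta_c$ and $\theta=\tanh\beta$. For an edge $f=vw\in E$ and any local function $\Phi$, the identity $e^{\beta\sigma_f}=\cosh\beta\,(1+\theta\sigma_f)$ gives
\begin{equation}\label{eq:rec}
\av{\sigma_v\Phi}_{E,h}=q_h\left[\av{\sigma_v\Phi}_{E\setminus f,h}+\theta\av{\sigma_w\Phi}_{E\setminus f,h}\right],\qquad q_h=\frac1{1+\theta\av{\sigma_f}_{E\setminus f,h}},
\end{equation}
where we omit $\beta$ from the notation.

Order the $2d$ lattice directions. A \emph{state} is a pair $(E,v)$. It is \emph{terminal} if no edge of $E$ contains $v$. Otherwise let $f=vw$ be the first such edge. We allow a step to $(E\setminus f,v)$ with weight $q_0$, and a step to $(E\setminus f,w)$ with weight $\theta q_0$. A \emph{history} $\omega$ is a finite, possibly empty, sequence of steps. Its weight $\wt(\omega)$ is the product of the weights of its steps, and its final state is $(E_\omega,v_\omega)$.

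Consider histories starting from $(E,v)$. Iterating \eqref{eq:rec} with $h=0$ and $\Phi=\sigma_z$ shows that those which end at their $j$-th time at $z$ have total weight at most $\av{\sigma_v\sigma_z}_{E,0}$. Each step taken from $z$ deletes an edge at $z$, so $j\leq2d+1$. Thus
\begin{equation}\label{eq:chain}
\sum_{\omega:\,v_\omega=z}\wt(\omega)\leq(2d+1)\,G_{\beta,0}(z-v).
\end{equation}
From now on histories start from $(\cE,0)$. Their total weight is finite, so the iteration of \eqref{eq:rec} leaves no remainder. In particular, those ending in a terminal state have total weight $\chi(\beta,0)$.

Set $\Delta(E,v)=0$ for terminal states, and otherwise
\[
\Delta(E,v)=\theta q_0\left[\av{\sigma_f}_{E\setminus f,h}-\av{\sigma_f}_{E\setminus f,0}\right]\av{\sigma_v}_{E,h}=\left(\frac{q_0}{q_h}-1\right)\av{\sigma_v}_{E,h}.
\]
By the GHS and Griffiths inequalities, $0\leq\Delta\leq M(\beta,h)^3$. With $\Phi=1$, \eqref{eq:rec} reads
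\[
\av{\sigma_v}_{E,h}=q_0\left[\av{\sigma_v}_{E\setminus f,h}+\theta\av{\sigma_w}_{E\setminus f,h}\right]-\Delta(E,v),
\]
while $\av{\sigma_v}_{E,h}=\tanh h$ in a terminal state. Iterating,
\begin{equation}\label{eq:Dyson}
M(\beta,h)=\chi(\beta,0)\tanh h-\sum_\omega\wt(\omega)\Delta(E_\omega,v_\omega).
\end{equation}

Let $\nu_\beta$ be the measure on subsets of $\cE$ obtained by giving mass $\wt(\omega)/\chi(\beta,0)$ to the translate $E_\omega-v_\omega$. It does not depend on $h$, and by \eqref{eq:chain} its total mass is at most $2d+1$. An edge can be missing only if the history has visited one of its endpoints. Splitting the history at such a visit and using \eqref{eq:chain} twice,
\begin{equation}\label{eq:thin}
\nu_\beta[f\notin E]\leq\frac C{\chi(\beta,0)}\sum_{u\in f}\sum_zG_{\beta,0}(z+u)\,G_{\beta,0}(u)\leq Cg(f).
\end{equation}
Choose a sequence $\beta\uparrow\beta_c$ along which $\nu_\beta$ converges weakly, in the product topology, to a measure $\nu$. Then $\nu$ also satisfies \eqref{eq:thin}. By \eqref{eq:local}, $\Delta(E,0)$ is jointly continuous in $E$ and $\beta\leq\beta_c$ for fixed $h$. Dividing \eqref{eq:Dyson} by $\chi(\beta,0)$, which diverges, we obtain at $\beta=\beta_c$
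\begin{equation}\label{eq:iso}
\tanh h=\int\Delta(E,0)\,d\nu(E)\qquad\text{for every }h>0.
\end{equation}

Since $\sum_fg(f)^2<\infty$, \eqref{eq:thin} shows that $\sum_{f\notin E}g(f)<\infty$ for $\nu$-almost every $E$. For such $E$, Lemmas~\ref{lem:ratio} and \ref{lem:two} show that $\Delta(E,0)/M(\beta_c,h)^3$ converges as $h\downarrow0$. This ratio lies in $[0,1]$, so by \eqref{eq:iso} and dominated convergence $h/M(\beta_c,h)^3$ has a finite limit $b$. Finally, $b>0$ because $M(\beta_c,h)\leq Ch^{1/3}$ \cite{AF86}.
\end{proof}

\section{Small momentum behavior of $\hat K$ near $\beta_c$}\label{sec:UV}
\begin{proof}[Proof of Proposition \ref{prop:UV}]
Here $h=0$ and $\beta_c/2\leq\beta<\beta_c$, and we display $\beta$ as a subscript. By \eqref{eq:Khat}, the functions $\zeta_\beta(k)=2(1-\cos k)\hat K_\beta(k)$ are nondecreasing and uniformly bounded. By Helly's theorem there are $\beta_j\uparrow\beta_c$ such that $\zeta_{\beta_j}$ converges pointwise to a nondecreasing function $\zeta$. Let $Z=\zeta(0+)$.

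We use Corollary~5.5 of \cite{AD21}: for $q\in\R^d$ near $0$, the Fourier transform of $G_\beta$ satisfies
\begin{equation}\label{eq:cone}
\hat K_\beta(\|q\|_1)-C\leq\hat G_\beta(q)\leq\hat K_\beta(|q|).
\end{equation}
Given $\epsilon\in(0,1/2)$, choose a Schwartz function $\phi$ with $\|\phi\|_2=1$ whose Fourier transform is supported within $\ell^1$-distance $\epsilon$ of $(1,0,\dots,0)$. For small $k$ put
\[
I_\beta=k^d\sum_{x,y}\phi(kx)\overline{\phi(ky)}\,G_\beta(x-y).
\]
This is an average of $\hat G_\beta(q)$ over $q$ within $\ell^1$-distance $\epsilon k$ of $\pm(k,0,\dots,0)$. By \eqref{eq:cone} and the monotonicity of $\hat K_\beta$ and $\zeta_\beta$,
\[
k^2I_\beta=\zeta_\beta(k)+O(\epsilon)+O(k^2).
\]
By \eqref{eq:SL} and \eqref{eq:IR}, $0\leq G_c(x)-G_\beta(x)\leq C|t|(1+|x|)^{4-d}$. Hence $|I_{\beta_j}-I_\beta|\leq C_\epsilon|t|k^{-4}$ whenever $\beta_j\geq\beta$. Letting $j\to\infty$,
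\[
|\zeta_\beta(k)-\zeta(k)|\leq C\epsilon+Ck^2+C_\epsilon|t|/k^2.
\]
Since $\epsilon$ is arbitrary, this proves the stated convergence.

Suppose that $Z=0$. The upper bound in \eqref{eq:cone} for small $q$, the infrared bound for the remaining $q$, and Parseval's identity would then give
\[
\sum_{x,y\in\Lambda_R}G_c(x-y)=\lim_j\sum_{x,y\in\Lambda_R}G_{\beta_j}(x-y)=o(R^{d+2}).
\]
This contradicts the lower bound in \eqref{eq:IR}, so $Z>0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Aiz82} M. Aizenman, Geometric analysis of $\varphi^4$ fields and Ising models, \emph{Comm. Math. Phys.} \textbf{86} (1982).
\bibitem{ABF87} M. Aizenman, D.J. Barsky and R. Fern\'andez, The phase transition in a general class of Ising-type models is sharp, \emph{J. Stat. Phys.} \textbf{47} (1987).
\bibitem{AD21} M. Aizenman and H. Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models, \emph{Ann. of Math.} \textbf{194} (2021); arXiv:1912.07973.
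\bibitem{ADS15} M. Aizenman, H. Duminil-Copin and V. Sidoravicius, Random currents and continuity of Ising model's spontaneous magnetization, \emph{Comm. Math. Phys.} \textbf{334} (2015).
\bibitem{AF86} M. Aizenman and R. Fern\'andez, On the critical behavior of the magnetization in high-dimensional Ising models, \emph{J. Stat. Phys.} \textbf{44} (1986).
\bibitem{BKLS89} J. Bricmont, H. Kesten, J.L. Lebowitz and R.H. Schonmann, A note on the Ising model in high dimensions, \emph{Comm. Math. Phys.} \textbf{122} (1989).
\bibitem{CJN20} F. Camia, J. Jiang and C.M. Newman, A Gaussian process related to the mass spectrum of the near-critical Ising model, \emph{J. Stat. Phys.} \textbf{179} (2020).
\bibitem{DP25} H. Duminil-Copin and R. Panis, New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions, \emph{Comm. Math. Phys.} \textbf{406} (2025); arXiv:2404.05700.
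\bibitem{FV17} S. Friedli and Y. Velenik, \emph{Statistical Mechanics of Lattice Systems}, Cambridge University Press (2017).
\bibitem{FILS78} J. Fr\"ohlich, R. Israel, E.H. Lieb and B. Simon, Phase transitions and reflection positivity. I, \emph{Comm. Math. Phys.} \textbf{62} (1978).
\bibitem{FSS76} J. Fr\"ohlich, B. Simon and T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, \emph{Comm. Math. Phys.} \textbf{50} (1976).
\bibitem{GHS70} R.B. Griffiths, C.A. Hurst and S. Sherman, Concavity of magnetization of an Ising ferromagnet in a positive external field, \emph{J. Math. Phys.} \textbf{11} (1970).
\bibitem{Leb74} J.L. Lebowitz, GHS and other inequalities, \emph{Comm. Math. Phys.} \textbf{35} (1974).
\bibitem{Lie80} E.H. Lieb, A refinement of Simon's correlation inequality, \emph{Comm. Math. Phys.} \textbf{77} (1980).
\bibitem{New80} C.M. Newman, Normal fluctuations and the FKG inequalities, \emph{Comm. Math. Phys.} \textbf{74} (1980).
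\bibitem{Pan24} R. Panis, The incipient infinite cluster of the FK-Ising model in dimensions $d\geq3$ and the susceptibility of the high-dimensional Ising model, arXiv:2406.15243.
\bibitem{Pan26} R. Panis, Mass scaling of the near-critical Ising model in dimensions $d\geq4$, arXiv:2608.24868.
\bibitem{Sak07} A. Sakai, Lace expansion for the Ising model, \emph{Comm. Math. Phys.} \textbf{272} (2007).
\bibitem{Sim80} B. Simon, Correlation inequalities and the decay of correlations in ferromagnets, \emph{Comm. Math. Phys.} \textbf{77} (1980).
\bibitem{Sok82} A.D. Sokal, An alternate constructive approach to the $\varphi^4_3$ quantum field theory, and a possible destructive approach to $\varphi^4_4$, \emph{Ann. Inst. H. Poincar\'e A} \textbf{37} (1982).
\end{thebibliography}
\end{document}
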